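\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\dR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\TAP}{\mathrm{TAP}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\Barr}{\mathrm{Bar}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\bfz}{\mathbf{z}}
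\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Slow mixing of the SK model just below the critical temperature]{Exponentially slow mixing of the Sherrington--Kirkpatrick model\\ just below the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Glauber dynamics for the Sherrington--Kirkpatrick model without external field. Its worst-case mixing time is polynomial at the critical inverse temperature $\beta=1$, and it was known to be exponential only for sufficiently large $\beta$. We prove that exponential slowness begins at the critical point: there is $\beta_0>1$ such that, for every $\beta\in(1,\beta_0)$, the mixing time is at least $\exp(c(\beta-1)^5N)$ with high probability. The same bound holds for the Ising antiferromagnet and the diluted spin glass on Erd\H{o}s--R\'enyi graphs of large constant degree, at couplings that exceed the Kesten--Stigum value by an arbitrarily small factor.

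The bottlenecks surround solutions of the Thouless--Anderson--Palmer equations that satisfy Plefka's condition strictly. To construct them, we adapt Boursier's Kac--Rice computation to a saddle point that violates the supersymmetric Ward identity, and we carry it out for two replicas.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting}

A spin glass is expected to slow down when it is cooled through its critical temperature. The extent of the slowdown depends on the height of the free-energy barriers that form. In the Sherrington--Kirkpatrick (SK) model the transition is continuous, and it is not clear that these barriers should be proportional to the volume.

Let $W$ be an $N\times N$ GOE matrix with off-diagonal variance $1/N$ and diagonal variance $2/N$. For $\beta>0$ and $A\subset\{-1,1\}^N$, set
\begin{equation}\label{eq:Ham}
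H(\sigma)=\frac\beta2\la\sigma,W\sigma\ra,\qquad Z(A)=\sum_{\sigma\in A}e^{H(\sigma)},\qquad G_N(A)=\frac{Z(A)}{Z(\{-1,1\}^N)}.
\end{equation}
The critical inverse temperature is $\beta=1$. One step of \emph{Glauber dynamics} picks a uniform site and resamples its spin from $G_N$, conditionally on the other spins. The \emph{mixing time} $\Tmix$ is the least number of steps after which the chain is within total variation distance $1/4$ of $G_N$, from every initial state.

At $\beta=1$ one has $\Tmix=N^{5/3+o(1)}$ \cite{OAIcrit}. Sellke \cite{Sel25} proved that $\Tmix\ge e^{cN}$ when $\beta$ is a sufficiently large constant. The question addressed here is: \emph{does exponential slowness start at the critical point, or only at some lower temperature?}

Near $\beta=1$ almost all spins flip freely, so a trap has to be described by a magnetization vector $\bfm\in(-1,1)^N$ and not by a configuration. The candidates are the solutions of the Thouless--Anderson--Palmer (TAP) equations \cite{TAP}.

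\begin{definition}[TAP states]
Write $q_\bfm=\frac1N\|\bfm\|^2$ and $\bfm=\tanh\bfy$ coordinatewise. We call $\bfm$ a \emph{TAP state} if
\begin{equation}\label{eq:TAP}
\beta W\bfm=\bfy+\beta^2(1-q_\bfm)\bfm .
\end{equation}
It satisfies the \emph{strict Plefka condition} \cite{Ple82} if $\frac{\beta^2}N\sum_i(1-m_i^2)^2<1$.
\end{definition}

We use the squared radius $q$ of our states as the small parameter. Throughout the paper, $q>0$ is small and is tied to $\beta$ by
\begin{equation}\label{eq:tq}
t:=\beta^2=\Bigl(1-2q+\frac{10}3q^2\Bigr)^{-1},\qquad\text{so that}\qquad q=\beta-1+O\bigl((\beta-1)^2\bigr).
\end{equation}

\subsection{Main results}

\subsubsection{Slow mixing}

\begin{theorem}[Exponential mixing time]\label{theorem:mixing}
There exists $\beta_0>1$ with the following property. For every $\beta\in(1,\beta_0)$ there is $c>0$ such that, for $N$ large enough,
\[
\dP\Bigl(\Tmix\ge\exp\bigl(10^{-5}(\beta-1)^5N\bigr)\Bigr)\ge1-e^{-cN}.
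\]
\end{theorem}

Together with \cite{OAIcrit}, this shows that the mixing time passes from polynomial to exponential at $\beta=1$, with no intermediate stretched-exponential phase. The theorem follows from a statement about the Gibbs measure alone.

\begin{definition}[Barrier height]\label{def:barrier}
For $\bfu\in[-1,1]^N$, let $r_\bfu(\sigma)=\la\sigma,\bfu\ra/(Nq)$ and
\[
I_\bfu=\{\sigma:r_\bfu(\sigma)\ge0.998\},\qquad S_\bfu=\{\sigma:0.996\le r_\bfu(\sigma)\le0.997\}.
\]
Let $\mc U$ be the set of $\bfu\in[-1,1]^N\cap(10^{-4}q\,\mathbb Z)^N$ for which $I_\bfu$ is nonempty. For $N$ large, $S_\bfu$ is then nonempty as well. We define
\[
\Barr_N=\max_{\bfu\in\mc U}\ \log\frac{Z(I_\bfu)}{Z(S_\bfu)}.
\]
\end{definition}

\begin{theorem}[Extensive barriers]\label{theorem:barrier}
For every $\beta\in(1,\beta_0)$,
\[
\liminf_{N\to\infty}\frac1N\E[\Barr_N]\ge3\cdot10^{-5}(\beta-1)^5 .
\]
\end{theorem}

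\begin{remark}
A move that flips at most $10^{-4}qN$ spins cannot jump over $S_\bfu$. Hence the proof of Theorem~\ref{theorem:mixing} applies to every Markov chain that preserves $G_N$ and makes only such moves. The numerical constants are not optimized.
\end{remark}

\subsubsection{Sparse random graphs}

Let $\mathbb G$ be an Erd\H{o}s--R\'enyi graph on $N$ vertices with edge probability $d/N$, and replace $H$ by
\begin{equation}\label{eq:sparse}
H_{\mathbb G}(\sigma)=\frac\beta{\sqrt d}\sum_{\{i,j\}\in\mathbb G}\xi_{ij}\sigma_i\sigma_j .
\end{equation}
Here either all $\xi_{ij}$ equal $-1$ (the antiferromagnet), or they are independent uniform signs (the diluted spin glass).

\begin{theorem}[Slow mixing on sparse graphs]\label{theorem:sparse}
For every $\beta\in(1,\beta_0)$ there is $d_0$ such that, for every fixed $d\ge d_0$, Glauber dynamics for either model \eqref{eq:sparse} satisfies $\Tmix\ge\exp(10^{-5}(\beta-1)^5N)$ with probability tending to $1$.
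\end{theorem}

The Kesten--Stigum threshold of these models is $d\tanh^2(\beta/\sqrt d)=1$, that is, $\beta=1+O(1/d)$. Theorem~\ref{theorem:sparse} thus reaches this threshold asymptotically in the degree.

\subsection{Literature on barriers in the SK model}

\subsubsection{Physics background}

Bray and Moore \cite{BM80} computed the mean number of TAP states and found the exponential rate $\frac8{81}(\beta-1)^6$ to leading order near criticality. This count does not by itself suggest extensive barriers. The states that dominate it have an isolated zero eigenvalue in their Hessian, and they come in minimum--saddle pairs with vanishing barriers \cite{ABM04,PR04,CGP04}. M\"uller, Leuzzi and Crisanti \cite{MLC06} studied this marginality and the stable states obtained by biasing the count. Our choice \eqref{eq:tq} is a bias of this kind. Barriers between equilibrium states are predicted to grow only like $N^{1/3}$ \cite{RM89,VV89}.

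\subsubsection{Rigorous approaches}

Rapid mixing was proved for $\beta<1/4$ by Eldan, Koehler and Zeitouni \cite{EKZ22}, and the range has since been extended; see for instance \cite{Wang26}. Simulated annealing samples from $G_N$ in polynomial time for all $\beta<1$ \cite{DHMR26,HLY26}.

Ben Arous and Jagannath \cite{BAJ18} derived exponential lower bounds from conditions on the Parisi measure that force a gap in its support. These do not apply here, since for $\beta$ slightly above $1$ the support is an interval \cite{Zhou25}. The closest earlier result is Sellke's theorem \cite{Sel25}. Its proof uses configurations whose local fields are bounded away from zero \cite{MSS23,DGZ23}. It needs $\beta$ large, so that the energy barrier dominates the entropy. In the other direction, for every $\beta>1$ the dynamics started from a typical Gibbs sample mixes in subexponential time \cite{OAItyp}. The traps of Theorem~\ref{theorem:barrier} therefore carry a vanishing part of the Gibbs measure.

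Our method comes from Boursier's computation of the complexity of supersymmetric TAP states \cite{Bou26}. We take three ideas from it.
\begin{enumerate}[label=(\roman*)]
\item The Gaussian density in the Kac--Rice formula is written in convex-dual form, and the remaining integral factorizes in the cavity fields $\bfy$.
\item The stability condition of the band around $\bfm$ determines the subordination function of the Hessian. The determinant then cancels a term of the Gaussian density.
\item The free energy of the band is identified through an optimality condition along the Auffinger--Chen diffusion.
\end{enumerate}
The paper \cite{Bou26} treats annealed and conditionally annealed counts, and does not consider dynamics. An earlier Kac--Rice analysis of TAP states is \cite{FMM21}.

We also use the generalized TAP theory of Chen, Panchenko and Subag \cite{CPS}. Second moments of numbers of critical points were used for spherical models by Subag \cite{Sub17}. Computing free energies conditionally on a TAP solution goes back to Bolthausen \cite{Bol19}; see also \cite{Hua24}. Combining a weak second moment bound with concentration is Frieze's argument \cite{Fri90}. The passage to sparse graphs uses Lindeberg's method \cite{Cha06}, in the spirit of \cite{DMS17}.

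\subsection{Perspectives}

We do not prove slow mixing for all $\beta>1$. Our constant $\beta_0$ is not explicit, and the interval between $\beta_0$ and the range of \cite{Sel25} remains open. The main obstacle is the two-replica inequality of Proposition~\ref{prop:var}, which we establish by an expansion in $q$. We also do not prove that the exponent $5$ is optimal.

\subsection{Outline of the proof and plan of the paper}

\paragraph{\bf Section \ref{section:var}: the variational problem.}
Counting TAP states of squared radius $q$ leads to a saddle point in two variables $(\Delta,\lambda)$. The variable $\Delta$ measures the failure of the Ward identity of \cite{Bou26}: the dual vector $\bfw$ satisfies $\frac1N\la\bfw,\bfm\ra=1-q+\Delta/t$, whereas the identity prescribes $1-q$. The change of variables $g=y-\Delta\tanh y$ makes the fields Gaussian and shows that all terms below order $q^6$ cancel. The same happens for two replicas with overlap $xq$. The coefficient of $q^6$ is then an explicit polynomial in $x$, which is maximal at $x=0$.

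\paragraph{\bf Section \ref{section:KR}: existence of trapping states.}
We apply the second moment method to a smoothed Kac--Rice integral. Guerra's interpolation shows that a slab next to a typical counted state has a free energy lower than its TAP free energy by a multiple of $q^5N$. Such states exist with probability at least $e^{-\eta N}$, for every $\eta>0$.

\paragraph{\bf Section \ref{section:proofs}: from states to barriers.}
The band around such a state carries the full TAP free energy, so there is a barrier. Since $\Barr_N$ concentrates, the barrier exists with high probability. The appendices treat the band and the Hessian.

\subsection{Notation}
\begin{itemize}
\item For $y\in\dR$ we write $m=\tanh y$ and $s=1-m^2$, and likewise for $y'$ and $y_i$.
\item For a pair $a,a'$ of numbers or vectors, $a_\pm=(a\pm a')/\sqrt2$. This convention applies to $y,m,\bfy,\bfm,\bfk$.
\item The letters $z$ and $\bfz$ denote standard Gaussians in $\dR$ and $\dR^N$, independent of everything else.
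\item $\mu_\bfy=\frac1N\sum_i\delta_{y_i}$, and $\mc W_2$ is the quadratic Wasserstein distance.
\item For a random variable, $O(q^j)$ means a bound of this order in every $L^p$, $p<\infty$.
\end{itemize}

\section{The variational problem near criticality}\label{section:var}

\subsection{Statement of the variational estimates}

Let $\mc B=[-\frac1{30},\frac1{30}]\times[-\frac1{10},\frac1{10}]$. For $(\Delta,\lambda)\in\mc B$, define
\begin{equation}\label{def:Psi1}
\Psi_1(t,q;\Delta,\lambda)=\log\int\exp\Bigl\{-\frac{(y-\Delta m)^2}{2tq}+\frac\lambda2\Bigl(\frac{m^2}q-1\Bigr)-\Delta s-\frac{\Delta^2}{2t}\Bigr\}\frac{\dd y}{\sqrt{2\pi tq}}.
\end{equation}
For $x\in(-1,1)$, $q_\pm=q(1\pm x)$ and $(\Delta_\pm,\lambda_\pm)\in\mc B$, define
\begin{multline}\label{def:Psi2}
\Psi_2(t,q,x;\Delta,\lambda)=\log\iint\prod_\pm\frac1{\sqrt{2\pi tq_\pm}}\exp\Bigl\{-\frac{(y_\pm-\Delta_\pm m_\pm)^2}{2tq_\pm}\\
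+\frac{\lambda_\pm}2\Bigl(\frac{m_\pm^2}{q_\pm}-1\Bigr)-\Delta_\pm\frac{s+s'}2-\frac{\Delta_\pm^2}{2t}\Bigr\}\,\dd y\,\dd y'.
\end{multline}
When $t$ and $q$ are related by \eqref{eq:tq}, we drop them from the notation. Given a law $\rho$ for $y$, set for $p\ge0$
\begin{equation}\label{def:F}
\mc F(r,p,\nu)=\frac t4(1-r^2q-p)^2+\frac{r^2}2\bigl(tq(1-q)-\E_\rho[ym]\bigr)+\nu rq+\E_\rho\log2\cosh\bigl(ry-\nu m+\sqrt{tp}\,z\bigr).
\end{equation}
We write $f_*=\mc F(1,0,0)$ and $\kappa=q^5/25000$.

\begin{proposition}\label{prop:var}
For every small enough $q>0$ there is $(\Delta_*,\lambda_*)\in\mc B$ such that the following holds. Let $\Sigma=\Psi_1(\Delta_*,\lambda_*)$, and let $\rho$ be the probability density proportional to the integrand of \eqref{def:Psi1} at $(\Delta_*,\lambda_*)$.
\begin{enumerate}[label=(\roman*)]
\item \emph{(Positive complexity.)} $\Sigma>0$.
\item \emph{(Two replicas.)} For all $x\in(-1,1)$ and $|\Delta_\pm|\le\frac1{30}$, one has $\min_{|\lambda_\pm|\le1/10}\Psi_2(x;\Delta,\lambda)\le2\Sigma$.
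\item \emph{(Law of the fields.)} The density $\rho$ is even and nonincreasing on $\dR_+$. Moreover $\E_\rho[m^2]=q$ and $t\,\E_\rho[s^2]<1$.
\item \emph{(Barrier.)} For $r\in[0.995,0.9975]$, the choices $\nu=q^2/6$ and $p=q(1-r^2)-q^2/6>0$ give $\mc F(r,p,\nu)\le f_*-\kappa$.
\end{enumerate}
\end{proposition}

\subsection{The saddle point}

\begin{lemma}\label{lemma:saddle}
The functions $\Psi_1$ and $\Psi_2$ extend smoothly to $t\in[1,2]$, $q\in[0,1]$ and $x\in[-1,1]$. Under \eqref{eq:tq}, for $q$ small and every $x$, the function $\Psi_2(x;\cdot)$ has a unique critical point in $\mc B^2$. Its critical value is
\[
\Sigma_2(q,x)=\max_\Delta\min_\lambda\Psi_2(x;\Delta,\lambda).
\]
This value is smooth in $(q,x)$ up to the boundary, and even in $x$. At $x=0$ the critical point has the form $\Delta_\pm=\Delta_*$, $\lambda_\pm=\lambda_*$, where $(\Delta_*,\lambda_*)$ is a critical point of $\Psi_1$. Moreover $\Sigma_2(q,0)=2\Psi_1(\Delta_*,\lambda_*)$.
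\end{lemma}

\begin{proof}
Substitute $y_\pm=\sqrt{q_\pm}\,\eta_\pm$. The addition formula for $\tanh$ gives
\[
\frac{m_\pm}{\sqrt{q_\pm}}=\eta_\pm\,\Theta(2q_\pm\eta_\pm^2,2q_\mp\eta_\mp^2),\qquad\Theta(a,a')=\frac{2\sinh(\sqrt a)/\sqrt a}{\cosh\sqrt a+\cosh\sqrt{a'}}\in(0,1].
\]
By comparison of power series, all derivatives of $\cosh\sqrt a$ and $\sinh(\sqrt a)/\sqrt a$ are bounded by $\cosh\sqrt a$ on $\dR_+$. Hence $\Theta$ has bounded derivatives of every order on $\dR_+^2$. Also $s+s'=2-m_+^2-m_-^2$.

The exponent in \eqref{def:Psi2} is therefore smooth in all parameters, with derivatives of polynomial growth in $\eta$, and it is at most $C-\|\eta\|^2/10$. This proves that $\Psi_2$ is smooth. The substitution $y'\to-y'$ shows that $\Psi_2$ is invariant under changing $x$ to $-x$ while exchanging the indices $\pm$. If $x=0$, $\Delta_+=\Delta_-$ and $\lambda_+=\lambda_-$, the integral factorizes and $\Psi_2=2\Psi_1$.

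At $(t,q)=(1,0)$ we have $\Psi_2=\sum_\pm\psi(\Delta_\pm,\lambda_\pm)$, where
\begin{equation}\label{eq:psi}
\psi(\Delta,\lambda)=-\frac12\log\bigl((1-\Delta)^2-\lambda\bigr)-\frac\lambda2-\Delta-\frac{\Delta^2}2=\Delta\lambda+\frac{\lambda^2}4+O(|\Delta|^3+|\lambda|^3).
\end{equation}
This function is strongly convex in $\lambda$. Its minimizer $\lambda=(1-\Delta)^2-1$ lies in $(-\frac1{10},\frac1{10})$, and the minimum equals $-\Delta^2$.

By the implicit function theorem, for small $q$ the function $\Psi_2$ still has a unique, interior minimizer in $\lambda$. The function $\min_\lambda\Psi_2$ is smooth and $C^2$-close to $-\Delta_+^2-\Delta_-^2$, uniformly in $x$. It thus has a unique critical point, which is its maximizer and is smooth in $(q,x)$. The remaining assertions follow from uniqueness and the symmetry above.
\end{proof}

\subsection{Expansion of the two-replica complexity}

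Let $v=tq$, and let $(g,g_r)$ be centered Gaussians with variance $v$ and correlation $r$. We use $\tanh g=g-\frac13g^3+\frac2{15}g^5+O(|g|^7)$ and $t=1+2q+\frac23q^2+O(q^3)$. Uniformly in $r\in[-1,1]$, they give
\begin{equation}\label{eq:C}
\begin{aligned}
C(r):=\E[\tanh g\tanh g_r]&=vr-2v^2r+v^3\bigl(5r+\tfrac23r^3\bigr)+O(q^4)\\
&=qr+q^3\bigl(-\tfrac73r+\tfrac23r^3\bigr)+O(q^4).
\end{aligned}
\end{equation}
Similarly, $C'(1)=v\,\E[\cosh^{-4}g]=q-\frac13q^3+O(q^4)$.

\begin{lemma}\label{lemma:expansion}
Fix $x\in(-1,1)$. As $q\to0$, the critical point of $\Psi_2(x;\cdot)$ satisfies
\[
\Delta_\pm=q^2d^*_\pm+O(q^3),\qquad\lambda_\pm=O(q^4),\qquad\text{where}\quad d_\pm^*=\frac56\pm\frac x3-\frac{x^2}3 .
\]
Moreover $\Sigma_2(q,x)=q^6\phi(x)+O(q^7)$, with
\[
\phi(x)=\frac{25-57x^2+48x^4-4x^6}{162}.
\]
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1: change of variables.}
Let $\bar\Delta=\frac12(\Delta_++\Delta_-)$, $\hat\Delta=\frac12(\Delta_+-\Delta_-)$, and
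\[
\mathbf\Delta=\begin{pmatrix}\bar\Delta&\hat\Delta\\\hat\Delta&\bar\Delta\end{pmatrix},\qquad S=\diag(s,s'),\qquad\binom g{g'}=\binom y{y'}-\mathbf\Delta\binom m{m'}.
\]
Since $\|\mathbf\Delta\|<1$, the map $(y,y')\mapsto(g,g')$ is a diffeomorphism of $\dR^2$, with Jacobian $\det(I-\mathbf\Delta S)$. Hence
\begin{equation}\label{eq:det2}
\begin{gathered}
\Psi_2=\log\E\exp\Bigl\{U+\sum_\pm\frac{\lambda_\pm}2\Bigl(\frac{m_\pm^2}{q_\pm}-1\Bigr)\Bigr\},\\
U=-\log\det(I-\mathbf\Delta S)-\tr(\mathbf\Delta S)-\frac{\tr\,\mathbf\Delta^2}{2t},
\end{gathered}
\end{equation}
where $(g,g')$ is centered Gaussian with variance $v$ and correlation $x$.

\smallskip\noindent\textbf{Step 2: expansion at $\lambda=0$.}
Take $\Delta_\pm=q^2d_\pm$ with $d$ bounded. Then $|U|\le Cq^4$ pointwise, and
\[
\binom m{m'}=\binom{\tanh g}{\tanh g'}+\mathbf\Delta\binom g{g'}+O(q^{7/2}).
\]
By \eqref{eq:C},
\[
\frac{\E[m_\pm^2]}{q_\pm}=\frac{C(1)\pm C(x)}{q(1\pm x)}+2\Delta_\pm+O(q^3)=1+2q^2(d_\pm-d_\pm^*)+O(q^3).
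\]
Therefore
\begin{equation}\label{eq:dlambda}
\partial_{\lambda_\pm}\Psi_2(x;q^2d,0)=q^2(d_\pm-d^*_\pm)+O(q^3).
\end{equation}
Up to errors $O(q^3)$, we also have $\E[m^2]=q$, $\E[m^4]=3q^2$ and $\E[m^2m'^2]=(1+2x^2)q^2$. With \eqref{eq:tq}, this gives
\[
\E[s^2]-\frac1t=-\frac{q^2}3+O(q^3),\qquad\E[ss']-\frac1t=-\frac{q^2}3-2(1-x^2)q^2+O(q^3).
\]
Expanding the logarithm in $U$ yields
\[
\E[U]=\bar\Delta^2\Bigl(\E[s^2]-\frac1t\Bigr)+\hat\Delta^2\Bigl(\E[ss']-\frac1t\Bigr)+\frac{\Delta_+^3+\Delta_-^3}3+O(q^7).
\]
Since $\log\E[e^U]=\E[U]+O(q^8)$, we obtain
\begin{equation}\label{eq:P}
\begin{gathered}
\Psi_2(x;q^2d,0)=q^6P_x(d)+O(q^7),\\
P_x(d)=\frac{d_+^3+d_-^3}3-\frac{d_+^2+d_-^2}6-\frac{1-x^2}2(d_+-d_-)^2 .
\end{gathered}
\end{equation}
The function $\Psi_2(x;q^2d,0)$ is smooth in $(q,d)$, so it equals $q^6$ times a smooth function. Differentiating in $d$ gives
\begin{equation}\label{eq:dDelta}
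\nabla_\Delta\Psi_2(x;q^2d,0)=O(q^4).
\end{equation}

\smallskip\noindent\textbf{Step 3: locating the critical point.}
By \eqref{eq:dlambda} and \eqref{eq:dDelta}, the gradient of $\Psi_2$ at $(q^2d^*,0)$ is $O(q^3)$. By \eqref{eq:psi}, the Hessian is uniformly invertible near the origin. Hence the critical point $(\Delta^c,\lambda^c)$ equals $(q^2d^*,0)+O(q^3)$.

Again by \eqref{eq:psi},
\[
0=\nabla_\Delta\Psi_2(x;\Delta^c,\lambda^c)=\nabla_\Delta\Psi_2(x;\Delta^c,0)+(I+o(1))\lambda^c,
\]
so \eqref{eq:dDelta} gives $\lambda^c=O(q^4)$. Stationarity in $\lambda$ then gives
\[
\Sigma_2(q,x)=\Psi_2(x;\Delta^c,0)+O(q^8)=q^6P_x(d^*)+O(q^7).
\]
Finally, with $\bar d=\frac56-\frac{x^2}3$,
\[
P_x(d^*)=\frac23\bar d^{\,3}+\frac29\bar dx^2-\frac13\bar d^{\,2}-\frac{x^2}{27}-\frac29x^2(1-x^2)=\phi(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:var}, (i)--(iii)]
Take $(\Delta_*,\lambda_*)$ from Lemma~\ref{lemma:saddle}. Lemma~\ref{lemma:expansion} at $x=0$ gives
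\begin{equation}\label{eq:star}
\Delta_*=\tfrac56q^2+O(q^3),\qquad\lambda_*=O(q^4),\qquad\Sigma=\tfrac{25}{324}q^6+O(q^7).
\end{equation}
This proves (i).

Since $\Sigma_2$ is jointly smooth, Lemma~\ref{lemma:expansion} identifies its Taylor coefficients in $q$ up to order $6$, for all $x\in[-1,1]$. Thus $\Sigma_2=q^6\phi(x)+q^7\chi(q,x)$, where $\chi$ is smooth and even in $x$. In particular $|\chi(q,x)-\chi(q,0)|\le Cx^2$. On $[-1,1]$ we have $57-48x^2+4x^4\ge13$, so
\[
\Sigma_2(q,x)-2\Sigma\le\Bigl(-\frac{13}{162}+Cq\Bigr)q^6x^2\le0 .
\]
This proves (ii).

For $y\ge0$ we have $0\le sm\le m\le y$. Since $(\Delta_*,\lambda_*)\in\mc B$, it follows that
\[
-(\log\rho)'(y)=\frac{(y-\Delta_*m)(1-\Delta_*s)}{tq}-\Bigl(\frac{\lambda_*}q+2\Delta_*\Bigr)sm\ge0 .
\]
The equation $\partial_\lambda\Psi_1=0$ reads $\E_\rho[m^2]=q$. By \eqref{eq:star} and the one-dimensional version of \eqref{eq:det2},
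\begin{equation}\label{eq:rho}
\text{under $\rho$, the variable $g=y-\Delta_*m$ has density $1+O(q^4)$ with respect to $\mc N(0,v)$.}
\end{equation}
Hence $\E_\rho[m^4]=3q^2+O(q^3)$ and $t\,\E_\rho[s^2]=1-\frac13q^2+O(q^3)$. This proves (iii).
\end{proof}

\begin{remark}
If $\frac{10}3$ is replaced by $3$ in \eqref{eq:tq}, the Plefka condition becomes marginal at order $q^2$. The same computation then gives $\Sigma\sim\frac8{81}q^6$, the value found in \cite{BM80}.
\end{remark}

\subsection{Expansion of the barrier}

\begin{proof}[Proof of Proposition~\ref{prop:var}, (iv)]
Let $p_0=q(1-r^2)$ and $y_r=ry+\sqrt{tp_0}\,z$, and set $m_r=\tanh y_r$, $s_r=1-m_r^2$. All errors below are uniform in $r\in[0,1]$.

\smallskip\noindent\textbf{Step 1: the value at $(p_0,0)$.}
Since $\E_\rho[s]=1-q$,
\[
\mc F(r,p_0,0)=\frac t4(1-q)^2+\E_\rho[f_r(y)],\qquad f_r(y)=\E_z\log2\cosh y_r-\frac{r^2}2(ym-vs).
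\]
The function $f_r$ is even. Its two terms have the same second derivative $r^2$ to leading order, so $|f_r''(y)|\le C(q+y^2)$. We apply \eqref{eq:rho} to $f_r-f_r(0)=O(q^2)$, and use $y=g+\Delta_*\tanh g+O(q^{9/2})$. This gives
\[
\E_\rho[f_r(y)]=\E[f_r(g)]+\Delta_*\E[f_r'(g)\tanh g]+O(q^6),\qquad g\sim\mc N(0,v).
\]
By Gaussian integration by parts, $\E[f_r(g)]=\E\log2\cosh g$ does not depend on $r$. Moreover $f_r'=r\E_z[m_r]-\frac{r^2}2(m+ys+2vsm)$. Another integration by parts and \eqref{eq:C} give
\[
\E[f_r'(g)\tanh g]=rC(r)-\frac{r^2}2\bigl(C(1)+C'(1)\bigr)=\frac23q^3(r^4-2r^2)+O(q^4).
\]
Subtracting the value at $r=1$, we obtain
\begin{equation}\label{eq:F0}
\mc F(r,p_0,0)-f_*=\frac59q^5(1-r^2)^2+O(q^6).
\end{equation}

\smallskip\noindent\textbf{Step 2: derivatives at $(p_0,0)$.}
By \eqref{eq:rho}, up to errors $O(q^4)$,
\[
\E[mm_r]=C(r)+2r\Delta_*q,\qquad\E[m_r^2]=C(1)+2r^2\Delta_*q .
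\]
Hence
\begin{align*}
\partial_\nu\mc F&=rq-\E[mm_r]=\tfrac23q^3r(1-r^2)+O(q^4),\\
\partial_p\mc F&=\tfrac t2\bigl(q-\E[m_r^2]\bigr)=\tfrac56q^3(1-r^2)+O(q^4).
\end{align*}
Up to errors $O(q^2)$, the second derivatives are
\[
\partial_{\nu\nu}\mc F=\E[m^2s_r]=q,\qquad\partial_{\nu p}\mc F=t\,\E[mm_rs_r]=rq,\qquad\partial_{pp}\mc F=\frac t2+\frac{t^2}4\E[4s_r-6s_r^2]=q .
\]
All third derivatives in $(p,\nu)$ are bounded by an absolute constant on $\{p\ge0\}$.

\smallskip\noindent\textbf{Step 3: conclusion.}
Put $h=1-r\in[\frac1{400},\frac1{200}]$. Taylor's formula and \eqref{eq:F0} give
\begin{align*}
\frac{\mc F(r,p_0-\frac{q^2}6,\frac{q^2}6)-f_*}{q^5}&=\frac59(1-r^2)^2+\frac{1-r^2}6\Bigl(\frac{2r}3-\frac56\Bigr)+\frac{1-r}{36}+O(q)\\
&=-\frac h{36}+\frac{73}{36}h^2-\frac{19}9h^3+\frac59h^4+O(q).
\end{align*}
On this interval the polynomial is at most $-h/60\le-1/24000$, which proves (iv).
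\end{proof}

\section{The Kac--Rice computation}\label{section:KR}

\subsection{Statement of the existence result}

From now on $q$ is small and fixed, and $\rho,\Sigma,f_*,\kappa$ are as in Proposition~\ref{prop:var}.

\begin{proposition}[Trapping TAP states]\label{prop:exist}
Let $\eta>0$. For $N$ large enough, with probability at least $e^{-\eta N}$ there is $\bfy\in\dR^N$ such that, with $\bfm=\tanh\bfy$,
\begin{enumerate}[label=(\roman*)]
\item $\mc W_2(\mu_\bfy,\rho)\le\eta$;
\item $\|\beta W\bfm-\bfy-t(1-q_\bfm)\bfm\|\le N^{-8}$;
\item $\log Z(\{0.995\le r_\bfm\le0.9975\})\le N(f_*-\kappa+\eta)$.
\end{enumerate}
\end{proposition}

Fix a small $\ve>0$ and put $\delta=N^{-10}$. We write $o_\ve(1)$ for a deterministic error that tends to $0$ when $N\to\infty$ and then $\ve\to0$. In this section and in Appendix~\ref{section:RMT}, the constants $c,C$ and those in $O(\cdot)$ may depend on $q$ and $\ve$.

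Choose $K=K(\ve)$ so that $\rho([-K,K])\ge e^{-\ve/2}$, and so that $\rho$ conditioned on $[-K,K]$ is within $\ve/2$ of $\rho$ in $\mc W_2$. By the law of large numbers and the pigeonhole principle, there are numbers $\bar q,\bar e$, depending on $N$, such that the set
\[
\Omega=\Bigl\{\bfy\in[-K,K]^N:\ \mc W_2(\mu_\bfy,\rho)\le\ve,\ \ |q_\bfm-\bar q|\le\delta,\ \ \bigl|\tfrac1N\la\bfy,\bfm\ra-\bar e\bigr|\le\delta\Bigr\}
\]
satisfies $\rho^{\otimes N}(\Omega)\ge e^{-\ve N}$ for large $N$. Note that $\bar q=q+o_\ve(1)$. Define
\[
b=t(1-\bar q),\qquad\bfk=\bfy+b\bfm,\qquad R(\bfy)=\bfk-\beta W\bfm,\qquad A(\bfy)=\diag(s_i^{-1}+b)-\beta W .
\]
The matrix $A$ is the Jacobian of $R$ with respect to $\bfm$. The Jacobian determinant with respect to $\bfy$ is $\det A\cdot\prod_is_i$.

\subsection{The landscape around a planted state}

Let $\varphi_\delta$ be the density of $\delta\bfz$. For $\bfy\in\Omega$, let $p_1(\bfy)=\E[\varphi_\delta(R(\bfy))]$. This is the density at $\bfk$ of $\beta W\bfm+\delta\bfz$, whose covariance is
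\[
\Gamma=(tq_\bfm+\delta^2)I+\frac tN\bfm\bfm^\top .
\]
Let $\dP_\bfy$ be the law of $W$ tilted by $\varphi_\delta(R(\bfy))/p_1(\bfy)$, and let $\Pi$ be the orthogonal projection onto $\bfm^\perp$.

The matrix $\Pi W\Pi$ is independent of $W\bfm$, so its law is unchanged under $\dP_\bfy$. Under $\dP_\bfy$, the vector $R(\bfy)$ is Gaussian with mean $\delta^2\Gamma^{-1}\bfk$ and covariance at most $\delta^2I$. Thus, with probability tending to $1$,
\begin{equation}\label{eq:E1}
\|R(\bfy)\|\le N^{-9}.
\end{equation}
On this event,
\begin{equation}\label{eq:planted}
\|\beta W-M-\beta\Pi W\Pi\|\le N^{-9},\qquad M=\frac{\bfk\bfm^\top+\bfm\bfk^\top}{\|\bfm\|^2}-\frac{\la\bfk,\bfm\ra}{\|\bfm\|^4}\bfm\bfm^\top .
\end{equation}

The next lemma is proved in Appendix~\ref{section:RMT}.

\begin{lemma}[Determinant]\label{lemma:det}
For $\ve$ small there is $c_1>0$ such that, with $\dP_\bfy$-probability tending to $1$ uniformly in $\bfy\in\Omega$,
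\begin{equation}\label{eq:E2}
A(\bfy)\succeq c_1I\qquad\text{and}\qquad\det A(\bfy)\prod_is_i\ge\exp\Bigl\{N\Bigl(\frac{b^2}{2t}-\ve\Bigr)\Bigr\}.
\end{equation}
\end{lemma}

\begin{lemma}[Free energy of the slab]\label{lemma:slab}
For $\ve$ small in terms of $\eta$, assertion \emph{(iii)} of Proposition~\ref{prop:exist} holds with $\dP_\bfy$-probability tending to $1$, uniformly in $\bfy\in\Omega$.
\end{lemma}

\begin{proof}
Split the slab into $O(N)$ nonempty slices $L$, on each of which $|r_\bfm-r|\le1/N$ for some $r\in[0.995,0.9975]$. Write $\sigma=\alpha\bfm+\Pi\sigma$. On $L$ we have $\alpha=r+o_\ve(1)$ and $\frac1N\|\Pi\sigma\|^2=1-r^2q+o_\ve(1)$. By \eqref{eq:planted},
\[
H(\sigma)=\alpha\la\sigma,\bfy\ra+\frac{\alpha^2}2\bigl(b\|\bfm\|^2-\la\bfy,\bfm\ra\bigr)+H(\Pi\sigma)+O(1).
\]
It therefore suffices to study $Y_1$, where for $\theta\in[0,1]$
\[
Y_\theta=\log\sum_{\sigma\in L}\exp\Bigl\{r\la\sigma,\bfy\ra+\sqrt\theta\,H(\Pi\sigma)+\sqrt{(1-\theta)tp}\,\la\bfz,\Pi\sigma\ra\Bigr\}.
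\]
Here $p$ and $\nu$ are as in Proposition~\ref{prop:var}(iv). This is Guerra's replica-symmetric interpolation \cite{Gue01}. Let $\la\cdot\ra_\theta$ be the associated Gibbs average and $Q_{ij}=\frac1N\la\Pi\sigma^i,\Pi\sigma^j\ra$. Gaussian integration by parts gives
\[
\frac1N\frac{\dd}{\dd\theta}\E[Y_\theta]=\frac t4\,\E\bigl\la(Q_{11}-p)^2-(Q_{12}-p)^2\bigr\ra_\theta\le\frac t4(1-r^2q-p)^2+o_\ve(1).
\]

In $Y_0$, replacing $\la\bfz,\Pi\sigma\ra$ by $\la\bfz,\sigma\ra$ costs at most $C|\la\bfz,\bfm\ra|$, whose mean is $O(\sqrt N)$. Add to the exponent the term $\nu(Nrq-\la\sigma,\bfm\ra)$, which is $O(1)$ on $L$, and extend the sum to the whole cube. This gives
\[
\frac1N\E[Y_0]\le\nu rq+\E_\rho\log2\cosh\bigl(ry-\nu m+\sqrt{tp}\,z\bigr)+o_\ve(1).
\]
By Gaussian concentration, $Y_1\le\E[Y_1]+\ve N$ on all slices, with probability $1-O(Ne^{-cN})$. Hence
\[
\frac1N\log Z(L)\le\mc F(r,p,\nu)+o_\ve(1)\le f_*-\kappa+o_\ve(1).
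\]
Summing over the slices finishes the proof.
\end{proof}

\subsection{The first moment}

Let $\mathrm{Good}(\bfy)$ be the event that \eqref{eq:E1}, \eqref{eq:E2} and assertion (iii) of Proposition~\ref{prop:exist} hold. We study
\[
X=\int_\Omega\varphi_\delta(R(\bfy))\,\mathbf 1_{\mathrm{Good}(\bfy)}\,\dd\bfy .
\]
This is a smoothed Kac--Rice integral from which the Jacobian has been omitted. For small $\ve$, the event $\{X>0\}$ implies the conclusion of Proposition~\ref{prop:exist}.

\begin{lemma}\label{lemma:first}
One has $\frac1N\log\E[X]\ge\Sigma-\frac{b^2}{2t}+o_\ve(1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:E1} and the two previous lemmas, $\E[X]\ge\frac12\int_\Omega p_1$. For any vectors $\bfk$ and $\bfm\neq0$,
\begin{equation}\label{eq:dual}
\Bigl\la\bfk,\Bigl(tq_\bfm I+\frac tN\bfm\bfm^\top\Bigr)^{-1}\bfk\Bigr\ra=\min_{\omega\in\dR}\Bigl\{\frac{\|\bfk-\omega\bfm\|^2}{tq_\bfm}+\frac{N\omega^2}t\Bigr\}.
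\end{equation}
The minimum is attained at $\omega=\la\bfk,\bfm\ra/(2\|\bfm\|^2)$. For this $\omega$, the inverse matrix maps $\bfk$ to $(\bfk-\omega\bfm)/(tq_\bfm)$.

Using the test value $\omega=b+\Delta_*$ in \eqref{eq:dual}, we get
\[
p_1(\bfy)\ge c\,(2\pi tq_\bfm)^{-N/2}\exp\Bigl\{-\frac{\|\bfy-\Delta_*\bfm\|^2}{2tq_\bfm}-\frac{N(b+\Delta_*)^2}{2t}\Bigr\}.
\]
On $\Omega$ we have $\sum_is_i=Nb/t+O(1)$ and $q_\bfm=q+o_\ve(1)$, and $\frac1N\|\bfy\|^2$ is bounded independently of $\ve$. Comparing with \eqref{def:Psi1}, we obtain
\[
p_1(\bfy)\ge\exp\Bigl\{N\Bigl(\Sigma-\frac{b^2}{2t}+o_\ve(1)\Bigr)\Bigr\}\prod_i\rho(y_i).
\]
We conclude by integrating over $\Omega$.
\end{proof}

\subsection{The second moment}

\begin{lemma}\label{lemma:second}
One has $\E[X^2]\le e^{No_\ve(1)}\E[X]^2$.
\end{lemma}

\begin{proof}
Write $X^2$ as an integral over $(\bfy,\bfy')\in\Omega^2$. We call a pair \emph{close} if $\|\bfy-\bfy'\|\le2/N$ or $\|\bfy+\bfy'\|\le2/N$.

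\smallskip\noindent\textbf{Step 1: close pairs.}
Assume $\mathrm{Good}(\bfy)$. On the ball $\|\bfm'-\bfm\|\le2/N$ we have $s_i'/s_i=1+O(1/N)$ for every $i$, and hence $A(\bfy')\succeq(1-C/N)A(\bfy)$. So $R$ is injective on this ball, and its Jacobian determinant with respect to $\bfy'$ is at least $c\,e^{N(b^2/2t-\ve)}$.

Since $\varphi_\delta$ integrates to $1$ and $R$ is odd, close pairs contribute at most $Ce^{-N(b^2/2t-\ve)}\E[X]$ to $\E[X^2]$. The term $b^2/2t$ cancels the one in Lemma~\ref{lemma:first}. As $\Sigma>0$, this contribution is at most $\E[X]^2$ for $\ve$ small and $N$ large.

\smallskip\noindent\textbf{Step 2: the two-point density.}
For the other pairs we drop the indicators and bound
\[
p_2(\bfy,\bfy')=\E[\varphi_\delta(R(\bfy))\varphi_\delta(R(\bfy'))].
\]
This is the density at $(\bfk_+,\bfk_-)$ of $(\beta W\bfm_++\delta\bfz,\ \beta W\bfm_-+\delta\bfz')$. Let $\Gamma_2$ be the covariance of this vector, and set
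\[
q_\pm=\frac{\|\bfm_\pm\|^2}N,\qquad\varrho_\pm=\frac{\|\bfy_\pm\|}{\|\bfm_\pm\|},\qquad e_\pm=\frac{\la\bfy_\pm,\bfm_\pm\ra}{\|\bfm_\pm\|^2},\qquad\Delta_\pm=\frac{e_\pm-b}2 .
\]
Each coordinate of $\bfm_\pm$ is that of $\bfy_\pm$ times a factor in $[\cosh^{-2}K,1]$. Hence $1\le e_\pm\le\varrho_\pm\le C$ and $q_\pm\ge cN^{-3}$. By the definition of $\Omega$,
\begin{equation}\label{eq:thin}
\la\bfm_+,\bfm_-\ra=O(N\delta),\qquad\la\bfk_+,\bfm_-\ra+\la\bfk_-,\bfm_+\ra=\la\bfk,\bfm\ra-\la\bfk',\bfm'\ra=O(N\delta).
\end{equation}

On $\dR^2\otimes\{\bfm,\bfm'\}^\perp$, the matrix $\Gamma_2$ acts as $(tQ+\delta^2I)\otimes I$, where $NQ$ is the Gram matrix of $\bfm_+,\bfm_-$. On the four remaining dimensions it is at least $\delta^2$. Thus \eqref{eq:thin} gives $\det\Gamma_2\ge N^{-C}(t^2q_+q_-)^N$.

For the quadratic form we use the dual bound $-\la a,\Gamma_2^{-1}a\ra\le\la\bfw,\Gamma_2\bfw\ra-2\la\bfw,a\ra$, with
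\[
a=(\bfk_+,\bfk_-),\qquad\bfw_\pm=\frac{\bfk_\pm-(b+\Delta_\pm)\bfm_\pm}{tq_\pm},\qquad\|\bfw_\pm\|\le CN^2 .
\]
The off-diagonal blocks of $\Gamma_2$ contribute
\[
\frac{2t}N\Bigl(\la\bfw_+,\bfw_-\ra\la\bfm_+,\bfm_-\ra+\la\bfw_+,\bfm_-\ra\la\bfw_-,\bfm_+\ra\Bigr).
\]
The first term is $o(1)$. By \eqref{eq:thin}, the numbers $q_+\la\bfw_+,\bfm_-\ra$ and $q_-\la\bfw_-,\bfm_+\ra$ have sum $O(N\delta)$, so their product is at most $CN^2\delta^2$. The second term is therefore at most $o(1)$. The diagonal blocks are evaluated by \eqref{eq:dual}, up to the error $\delta^2\|\bfw\|^2=o(1)$. We conclude that
\begin{equation}\label{eq:p2}
p_2(\bfy,\bfy')\le N^C\prod_\pm(2\pi tq_\pm)^{-N/2}\exp\Bigl\{-\frac{\|\bfy_\pm-\Delta_\pm\bfm_\pm\|^2}{2tq_\pm}-\frac{N(b+\Delta_\pm)^2}{2t}\Bigr\}.
\end{equation}

Put $x=(q_+-q_-)/(q_++q_-)$, so that $q_\pm=\bar q(1\pm x)(1+O(\delta))$. Partition the pairs into $N^C$ cells on which $x$, $\Delta_\pm$ and $\varrho_\pm$ vary by at most $\delta$. In each cell, freeze these parameters at their values at one point, and replace $q_\pm$ by $\bar q(1\pm x)$. Since $1\pm x\ge cN^{-3}$, this changes \eqref{eq:p2} by a bounded factor.

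\smallskip\noindent\textbf{Step 3: cells with $|\Delta_+|,|\Delta_-|\le1/30$.}
For $|\lambda_\pm|\le1/10$, we have on the cell
\[
\frac{\lambda_\pm}2\Bigl(\frac{\|\bfm_\pm\|^2}{\bar q(1\pm x)}-N\Bigr)=O(1),\qquad\frac{Nb}t=\sum_i\frac{s_i+s_i'}2+O(1).
\]
Insert these relations in \eqref{eq:p2} and extend the integral to $\dR^{2N}$, where it factorizes. The cell contributes at most
\[
N^C\exp\Bigl\{N\Bigl(\min_\lambda\Psi_2(t,\bar q,x;\Delta,\lambda)-\frac{b^2}t\Bigr)\Bigr\}\le\exp\Bigl\{N\Bigl(2\Sigma-\frac{b^2}t+o_\ve(1)\Bigr)\Bigr\}.
\]
The last step uses the uniform continuity of $\Psi_2$ and Proposition~\ref{prop:var}(ii).

\smallskip\noindent\textbf{Step 4: the remaining cells.}
Since $e_\pm=b+2\Delta_\pm$, each exponent in \eqref{eq:p2} equals $-\frac N{2t}(\varrho_\pm^2-2\Delta_\pm^2+b^2)$. The cell lies in a product of two balls, of volume at most $C\prod_\pm(2\pi\mathrm e\,q_\pm\varrho_\pm^2)^{N/2}$. As $t\ge1$, it contributes at most $N^Ce^{N(\ell_++\ell_--b^2/t)}$, where
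\[
\ell_\pm=\frac12+\log\varrho_\pm-\frac{\varrho_\pm^2}{2t}+\frac{\Delta_\pm^2}t .
\]
For $\ve$ small we have $|t-1|\le3q$ and $|b-1|\le3q$, and so $2|\Delta_\pm|\le\varrho_\pm-1+3q$. Using $\log\varrho\le\varrho-1$, we get for an absolute constant $C_0$ and small $q$
\[
\ell_\pm\le-\tfrac14(\varrho_\pm-1)^2+C_0q\varrho_\pm^2\le-\tfrac18(\varrho_\pm-1)^2+2C_0q .
\]
In these cells one of the $|\Delta_\pm|$ exceeds $1/30$, so the corresponding $\varrho_\pm-1$ is at least $1/20$. Hence $\ell_++\ell_-<0<2\Sigma$ for small $q$.

Summing over all cells and using Lemma~\ref{lemma:first} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
By the Cauchy--Schwarz inequality and Lemma~\ref{lemma:second},
\[
\dP(X>0)\ge\frac{\E[X]^2}{\E[X^2]}\ge e^{-\eta N}
\]
for $\ve$ small and $N$ large.
\end{proof}

\section{From TAP states to slow mixing}\label{section:proofs}

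Choose $\beta_0>1$ so that, for $\beta\in(1,\beta_0)$, the results above apply and $\kappa\ge3\cdot10^{-5}(\beta-1)^5$. Each $H(\sigma)$ has variance $Nt/2$, so $\Barr_N$ is a $\sqrt{2Nt}$-Lipschitz function of standard Gaussians. Hence, for $a>0$,
\begin{equation}\label{eq:conc}
\dP\bigl(|\Barr_N-\E[\Barr_N]|\ge aN\bigr)\le2e^{-a^2N/(4t)}.
\end{equation}

\subsection{The barrier and the bottleneck}

The next lemma is proved in Appendix~\ref{section:band}.

\begin{lemma}[Free energy of the band]\label{lemma:band}
Let $\eta>0$ be small. For $N$ large, with probability at least $1-e^{-N}$, every $\bfy\in\dR^N$ with $\mc W_2(\mu_\bfy,\rho)\le\eta$ satisfies
\[
\log Z\bigl(\{|\la\sigma-\bfm,\bfm\ra|<\eta N\}\bigr)\ge H(\bfm)+\sum_i(\log2\cosh y_i-y_im_i)+\frac{Nt}4(1-q_\bfm)^2-\eta N .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{theorem:barrier}]
The events of Proposition~\ref{prop:exist} and Lemma~\ref{lemma:band} hold together with probability at least $\frac12e^{-\eta N}$. Let $\bfy$ be given by the proposition. Then
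\[
2H(\bfm)=\la\bfy,\bfm\ra+Ntq_\bfm(1-q_\bfm)+o(1).
\]
So the lower bound in Lemma~\ref{lemma:band} is at least $N(f_*-C\eta)$, with $C$ independent of $\eta$.

Round $\bfm$ toward $0$ to a grid point $\bfu$, so that $|r_\bfu-r_\bfm|\le10^{-4}$. For small $\eta$, the set $I_\bfu$ contains the band of Lemma~\ref{lemma:band}, and $S_\bfu\subset\{0.995\le r_\bfm\le0.9975\}$. Therefore
\[
\dP\bigl(\Barr_N\ge N(\kappa-C\eta)\bigr)\ge\tfrac12e^{-\eta N}.
\]
Comparing with \eqref{eq:conc} gives $\liminf\frac1N\E[\Barr_N]\ge\kappa-C\eta-2\sqrt{t\eta}$. We let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:mixing}]
Let $\bfu$ attain $\Barr_N$, and let $V=\{r_\bfu\ge0.9965\}$. The sets $V$ and $-V$ are disjoint and have the same Gibbs mass, so $G_N(V)\le1/2$. One spin flip changes $r_\bfu$ by at most $2/(Nq)$. For large $N$, the chain can thus leave $V$ only from $S_\bfu$.

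Since $I_\bfu\subset V$, the bottleneck ratio of $V$ is at most $G_N(S_\bfu)/G_N(I_\bfu)$. The mixing time is at least one quarter of the inverse bottleneck ratio \cite[Theorem 7.4]{LP17}, so
\begin{equation}\label{eq:bottleneck}
\Tmix\ge\tfrac14e^{\Barr_N}.
\end{equation}
We conclude by Theorem~\ref{theorem:barrier} and \eqref{eq:conc}.
\end{proof}

\subsection{Transfer to sparse graphs}

\begin{proof}[Proof of Theorem~\ref{theorem:sparse}]
For $J=(J_{ij})_{i<j}$, let $\Barr_N(J)$ be the barrier height of the Hamiltonian $\sum_{i<j}J_{ij}\sigma_i\sigma_j$. The bound \eqref{eq:bottleneck} holds for every $J$. The diagonal of $W$ only adds a constant to $H$, so Theorem~\ref{theorem:barrier} concerns $\Barr_N(\beta W)$.

The couplings $J$ of \eqref{eq:sparse} are independent. They have mean $-a/N$ with $a\in\{0,\beta\sqrt d\}$, variance $t/N+O(d/N^2)$, and third absolute central moment $O(1/(N\sqrt d))$.

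\smallskip\noindent\textbf{Step 1: the mean.}
Subtracting $a/N$ from all couplings multiplies the Gibbs weights by $\exp(-\frac a{2N}\la\sigma,\mathbf 1\ra^2)$, up to a constant. The law of $W$ and the set $\mc U$ are invariant under sign changes of the coordinates. We may therefore replace $\mathbf 1$ by an independent uniform $\tau\in\{-1,1\}^N$.

Take $\bfu$ attaining $\Barr_N(\beta W)$. The new factor decreases $Z(S_\bfu)$. By Jensen's inequality, it decreases $\log Z(I_\bfu)$ by at most the average of $\frac a{2N}\la\sigma,\tau\ra^2$ under $G_N(\cdot\mid I_\bfu)$. The mean of this average over $\tau$ is $a/2$. Hence
\[
\E[\Barr_N(\beta W-a/N)]\ge\E[\Barr_N(\beta W)]-a/2 .
\]

\smallskip\noindent\textbf{Step 2: Lindeberg replacement.}
For $\theta\ge1$, let
\[
B_\theta(J)=\frac1\theta\log\sum_{\bfu\in\mc U}\Bigl(\frac{Z(I_\bfu)}{Z(S_\bfu)}\Bigr)^\theta .
\]
Then $0\le B_\theta-\Barr_N\le C_qN/\theta$. The first three derivatives of $\log Z(I_\bfu)$ and $\log Z(S_\bfu)$ in a coupling $J_{ij}$ are cumulants of $\sigma_i\sigma_j$, and so are bounded. Those of $B_\theta$ are thus bounded by $C\theta^2$. Replacing the couplings one at a time and using Taylor's formula, we obtain
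\[
\bigl|\E[B_\theta(J)]-\E[B_\theta(\beta W-a/N)]\bigr|\le C\theta^2\bigl(d+N/\sqrt d+\sqrt N\bigr).
\]
Choose $\theta$ large and then $d_0$ large. For $d\ge d_0$ this gives
\[
\liminf_{N\to\infty}\frac1N\E[\Barr_N(J)]\ge2\cdot10^{-5}(\beta-1)^5 .
\]
The function $\Barr_N$ is $2$-Lipschitz in each coupling, so its variance is $O(N)$ by the Efron--Stein inequality. Chebyshev's inequality and \eqref{eq:bottleneck} finish the proof.
\end{proof}

\appendix

\section{Properties of the TAP correction}\label{section:band}

\subsection{Two results on the generalized TAP free energy}

Let $\bfm\in(-1,1)^N$, and let $\zeta$ be a probability measure on $[q_\bfm,1]$. Let $\Phi_\zeta$ solve
\[
\partial_r\Phi_\zeta=-\frac t2\bigl(\partial_{yy}\Phi_\zeta+\zeta([q_\bfm,r])(\partial_y\Phi_\zeta)^2\bigr),\qquad\Phi_\zeta(1,y)=\log2\cosh y .
\]
Write $\Phi_\zeta^*$ for its Legendre transform in $y$, and set
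\begin{equation}\label{def:TAPm}
\TAP(\bfm)=\inf_\zeta\Bigl\{-\frac1N\sum_i\Phi_\zeta^*(q_\bfm,m_i)-\frac t2\int_{q_\bfm}^1r\,\zeta([q_\bfm,r])\,\dd r\Bigr\}.
\end{equation}
We use the following known facts.

\begin{enumerate}[label=(\alph*)]
\item For every $\eta>0$ and $N$ large, with probability at least $1-e^{-N}$, all $\bfm\in(-1,1)^N$ satisfy
\[
\log Z\bigl(\{|\la\sigma-\bfm,\bfm\ra|<\eta N\}\bigr)\ge H(\bfm)+N\,\TAP(\bfm)-\eta N .
\]
This follows from the lower bound in \cite[Theorem 1]{CPS} by dropping the constraints between replicas.

\item The functional in \eqref{def:TAPm} is convex in $\zeta$. By its first-order optimality condition, $\delta_{q_\bfm}$ is the minimizer whenever
\[
\int_{q_\bfm}^r\bigl(\E[\tanh^2X_{r'}]-r'\bigr)\,\dd r'\le0\qquad\text{for all }r\in[q_\bfm,1].
\]
Here $X$ is the Auffinger--Chen diffusion $\dd X_r=t\tanh(X_r)\,\dd r+\sqrt t\,\dd B_r$, with $X_{q_\bfm}\sim\mu_\bfy$. See \cite{CPS} and \cite[Appendix B.2]{Bou26}.
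\end{enumerate}

\subsection{Replica symmetry of the band}

\begin{proof}[Proof of Lemma~\ref{lemma:band}]
For $\zeta=\delta_{q_\bfm}$ we have $\Phi_\zeta(r,y)=\log2\cosh y+\frac t2(1-r)$. The functional in \eqref{def:TAPm} then equals
\[
\frac1N\sum_i(\log2\cosh y_i-y_im_i)+\frac t4(1-q_\bfm)^2 .
\]
By (a), it remains to check the condition in (b). We have $\E[\tanh^2X_{q_\bfm}]=q_\bfm$, and It\^o's formula gives $\frac{\dd}{\dd r}\E[\tanh^2X_r]=t\,\E[\cosh^{-4}X_r]$. It suffices to show that this derivative is at most $1$.

First start the diffusion from $\rho$. Put $a=t(r-q_\bfm)$, and let $\gamma_a$ be the centered Gaussian density of variance $a$. The diffusion is the Doob transform of Brownian motion by $\cosh$, so
\[
\E[\cosh^{-4}X_r]=e^{-a/2}\int\cosh^{-3}(y)\,\Bigl(\gamma_a*\frac\rho{\cosh}\Bigr)(y)\,\dd y .
\]
If $f_1,f_2\ge0$ are even and nonincreasing on $\dR_+$, then $\int f_1(\gamma_a*f_2)\le\int f_1f_2$. This is clear for indicators of centered intervals, and the general case follows by superposition. With Proposition~\ref{prop:var}(iii), it gives
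\[
t\,\E[\cosh^{-4}X_r]\le t\,\E_\rho[s^2]<1 .
\]
The drift is $t$-Lipschitz. By Gr\"onwall's lemma, starting from $\mu_\bfy$ instead of $\rho$ changes the left side by at most $C\eta$, uniformly in $r$. The claim follows for small $\eta$.
\end{proof}

\section{Random matrix computations}\label{section:RMT}

We prove Lemma~\ref{lemma:det}. By \eqref{eq:planted}, we may replace $A(\bfy)$ by
\[
A_0=\diag(s_i^{-1}+b)-M-\beta\Pi W\Pi,
\]
where $W$ is a GOE matrix. For $\ve$ small there is $c>0$ such that, on $\Omega$,
\begin{equation}\label{eq:Omega}
\frac tN\sum_is_i=b+O(\delta),\qquad\frac tN\sum_is_i^2\le1-c,\qquad\frac1N\sum_iy_i(m_i-s_iy_i)\ge c .
\end{equation}
The last bound holds because $y(m-sy)$ is Lipschitz and is positive for $y\ne0$.

\subsection{Positivity of the Hessian}

Let $\bar A=\diag(s_i^{-1}+b)-M-b\Pi$. For $\bfw\in\dR^N$ and $\alpha=\la\bfw,\bfm\ra/\|\bfm\|^2$, the terms containing $b$ cancel, and
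\[
\la\bfw,\bar A\bfw\ra=\sum_i\frac{(w_i-\alpha s_iy_i)^2}{s_i}+\alpha^2\sum_iy_i(m_i-s_iy_i).
\]
Since $s_i\le1$ and $|s_iy_i|\le1$, \eqref{eq:Omega} gives $\bar A\succeq2c_2I$ for some $c_2>0$.

For small $\gamma\in(0,c_2)$, let $B=\bar A-\gamma\Pi\succeq c_2I$. This matrix differs from $\diag(s_i^{-1}-\gamma)$ by a matrix of rank at most $2$. By \eqref{eq:Omega}, we can fix $\gamma$ and $c_3>0$ so that, for large $N$,
\begin{equation}\label{eq:trace}
\frac tN\tr B^{-1}=\frac tN\sum_i\frac{s_i}{1-\gamma s_i}+O(1/N)\le(1-c_3)(b+\gamma).
\end{equation}
Note that $A_0=B+(b+\gamma)\Pi-\beta\Pi W\Pi$.

Compare the Gaussian processes $\la\bfu,W\bfu\ra$ and $\frac2{\sqrt N}\|\bfu\|\la\bfz,\bfu\ra$. The increment variance of the second between $\bfu$ and $\bfu'$ exceeds that of the first by
\[
\frac2N\Bigl[(\|\bfu\|^2-\|\bfu'\|^2)^2+2\bigl(\|\bfu\|\|\bfu'\|-\la\bfu,\bfu'\ra\bigr)^2\Bigr]\ge0 .
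\]
The Sudakov--Fernique inequality for processes with equal means thus gives
\[
-\E[\lambda_{\min}(A_0)]\le\E\max_{\|\bfw\|=1}\Bigl\{\frac{2\beta}{\sqrt N}\|\Pi\bfw\|\la\Pi\bfz,\bfw\ra-(b+\gamma)\|\Pi\bfw\|^2-\la\bfw,B\bfw\ra\Bigr\}.
\]
The expression in braces is at most
\[
\frac{t\la\Pi\bfz,\bfw\ra^2}{N(b+\gamma)}-\la\bfw,B\bfw\ra\le\Bigl(\frac{t\la\Pi\bfz,B^{-1}\Pi\bfz\ra}{N(b+\gamma)}-1\Bigr)\la\bfw,B\bfw\ra .
\]
The fraction on the right has variance $O(1/N)$, and by \eqref{eq:trace} its mean is at most $1-c_3$. Since $c_2I\preceq B\preceq CI$, we get $\E[\lambda_{\min}(A_0)]\ge c_2c_3-o(1)$. Gaussian concentration gives the first part of \eqref{eq:E2}, with $c_1=c_2c_3/2$.

\subsection{Determinant asymptotics}

To prove uniformity, it suffices to treat sequences $\bfy\in\Omega$ along which $\mu_\bfy$ converges. Let $\E'$ denote expectation under the limit, and keep the letter $b$ for the limit of $b$. Then $b=t\,\E'[s]$ and $t\,\E'[s^2]<1$.

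Perturbations of bounded rank do not affect the limiting spectral measure. By Pastur's theorem \cite{Pas72}, the spectral measure of $A_0$ converges in probability to the free convolution $\pi$ of the law of $s^{-1}+b$ with the semicircle law of variance $t$. With high probability the spectrum lies in $[c_1,C]$, so $\frac1N\log\det A_0\to\int\log x\,\dd\pi(x)$.

For large $a>0$, the same theorem identifies $t\int(x+a)^{-1}\dd\pi(x)$ as the small solution $\omega$ of
\[
\omega=t\,\E'\Bigl[\frac1{s^{-1}+b+a-\omega}\Bigr].
\]
For every $a\ge0$, the right side maps $[0,b]$ into itself with slope at most $t\,\E'[s^2]<1$. It therefore has a unique fixed point $\omega(a)\in[0,b]$, which is analytic in $a$, and $\omega(0)=b$. By analytic continuation, $\omega(a)=t\int(x+a)^{-1}\dd\pi(x)$ for all $a\ge0$. It follows that
\[
\int\log(x+a)\,\dd\pi(x)=\E'\log\bigl(s^{-1}+b+a-\omega(a)\bigr)+\frac{\omega(a)^2}{2t},
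\]
because both sides have derivative $\omega(a)/t$ and their difference vanishes as $a\to\infty$. At $a=0$ the right side equals $-\E'[\log s]+b^2/(2t)$. This proves the second part of \eqref{eq:E2}.\qed

\begin{thebibliography}{DHMR26}

\bibitem[ABM04]{ABM04} T. Aspelmeier, A. J. Bray and M. A. Moore. Complexity of Ising spin glasses. \emph{Phys. Rev. Lett.} 92, 2004.

\bibitem[BAJ18]{BAJ18} G. Ben Arous and A. Jagannath. Spectral gap estimates in mean field spin glasses. \emph{Comm. Math. Phys.} 361, 2018.

\bibitem[Bol19]{Bol19} E. Bolthausen. A Morita type proof of the replica-symmetric formula for SK. In \emph{Statistical Mechanics of Classical and Disordered Systems}. Springer, 2019.

\bibitem[Bou26]{Bou26} J. Boursier. The Legendre structure of the TAP complexity for the Ising spin glass. arXiv:2604.20660, 2026.

\bibitem[BM80]{BM80} A. J. Bray and M. A. Moore. Metastable states in spin glasses. \emph{J. Phys. C} 13, 1980.

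\bibitem[CGP04]{CGP04} A. Cavagna, I. Giardina and G. Parisi. Numerical study of metastable states in Ising spin glasses. \emph{Phys. Rev. Lett.} 92, 2004.

\bibitem[Cha06]{Cha06} S. Chatterjee. A generalization of the Lindeberg principle. \emph{Ann. Probab.} 34, 2006.

\bibitem[CPS23]{CPS} W.-K. Chen, D. Panchenko and E. Subag. Generalized TAP free energy. \emph{Comm. Pure Appl. Math.} 76, 2023.

\bibitem[DGZ23]{DGZ23} Y. Dandi, D. Gamarnik and L. Zdeborov\'a. Maximally-stable local optima in random graphs and spin glasses: phase transitions and universality. Preprint, 2023.

\bibitem[DMS17]{DMS17} A. Dembo, A. Montanari and S. Sen. Extremal cuts of sparse random graphs. \emph{Ann. Probab.} 45, 2017.

\bibitem[DHMR26]{DHMR26} H. Du, B. Huang, S. Mohanty and A. Rajaraman. Sampling from the Sherrington--Kirkpatrick model up to criticality. arXiv:2610.17717, 2026.

\bibitem[EKZ22]{EKZ22} R. Eldan, F. Koehler and O. Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields} 182, 2022.

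\bibitem[FMM21]{FMM21} Z. Fan, S. Mei and A. Montanari. TAP free energy, spin glasses and variational inference. \emph{Ann. Probab.} 49, 2021.

\bibitem[Fri90]{Fri90} A. M. Frieze. On the independence number of random graphs. \emph{Discrete Math.} 81, 1990.

\bibitem[Gue01]{Gue01} F. Guerra. Sum rules for the free energy in the mean field spin glass model. \emph{Fields Inst. Commun.} 30, 2001.

\bibitem[HLY26]{HLY26} Z. Hou, J. Liu and Y. Yu. Simulated annealing and weak Poincar\'e inequalities with inverse-polynomial accuracy for the Sherrington--Kirkpatrick model. arXiv:2610.09882, 2026.

\bibitem[Hua24]{Hua24} B. Huang. Capacity threshold for the Ising perceptron. In \emph{FOCS}, 2024.

\bibitem[LP17]{LP17} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}. Second edition, AMS, 2017.

\bibitem[MSS23]{MSS23} D. Minzer, A. Sah and M. Sawhney. On perfectly friendly bisections of random graphs. Preprint, 2023.

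\bibitem[MLC06]{MLC06} M. M\"uller, L. Leuzzi and A. Crisanti. Marginal states in mean-field glasses. \emph{Phys. Rev. B} 74, 2006.

\bibitem[Ope26a]{OAIcrit} OpenAI. Critical mixing in the Sherrington--Kirkpatrick model. Preprint, github.com/openai/math, 2026.

\bibitem[Ope26b]{OAItyp} OpenAI. A typical-start upper bound for low-temperature SK Glauber dynamics. Preprint, github.com/openai/math, 2026.

\bibitem[PR04]{PR04} G. Parisi and T. Rizzo. On supersymmetry breaking in the computation of the complexity. \emph{J. Phys. A} 37, 2004.

\bibitem[Pas72]{Pas72} L. A. Pastur. On the spectrum of random matrices. \emph{Theoret. and Math. Phys.} 10, 1972.

\bibitem[Ple82]{Ple82} T. Plefka. Convergence condition of the TAP equation for the infinite-ranged Ising spin glass model. \emph{J. Phys. A} 15, 1982.

\bibitem[RM89]{RM89} G. J. Rodgers and M. A. Moore. Distribution of barrier heights in infinite-range spin glass models. \emph{J. Phys. A} 22, 1989.

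\bibitem[Sel25]{Sel25} M. Sellke. Exponentially slow mixing of the low temperature SK model. arXiv:2511.22621, 2025.

\bibitem[Sub17]{Sub17} E. Subag. The complexity of spherical $p$-spin models---a second moment approach. \emph{Ann. Probab.} 45, 2017.

\bibitem[TAP77]{TAP} D. J. Thouless, P. W. Anderson and R. G. Palmer. Solution of `Solvable model of a spin glass'. \emph{Philos. Mag.} 35, 1977.

\bibitem[VV89]{VV89} D. Vertechi and M. A. Virasoro. Energy barriers in SK spin-glass model. \emph{J. Physique} 50, 1989.

\bibitem[Wan26]{Wang26} S. Wang. Optimal mixing of Glauber dynamics for the Sherrington--Kirkpatrick model at $\beta<1/2$. arXiv:2608.22159, 2026.

\bibitem[Zho25]{Zhou25} Y. Zhou. Existence of full replica symmetry breaking for the Sherrington--Kirkpatrick model at low temperature. Preprint, 2025.

\end{thebibliography}

\end{document}
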